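# Fictitious play in zero-sum games takes $n^{\tilde\Theta(\varepsilon^{-2/3})}$ rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that fictitious play reaches duality gap $\varepsilon$ in every $n\times n$ zero-sum game with payoffs in $[-1,1]$ within $n^{O(\varepsilon^{-2/3})}$ rounds, under any tie-breaking. The best previous guarantee, due to Robinson (1951) and Shapiro (1958), is exponential in $n$. We also construct games in which best responses are unique after the opening move and $n^{\Omega(\varepsilon^{-2/3}/\log(1/\varepsilon))}$ rounds are necessary. Thus fictitious play is a polynomial-time approximation scheme, and the exponent $2/3$ is optimal.

## 1. Introduction

Let $G\in[-1,1]^{m\times n}$, with $mn\ge2$. In rounds $t=0,1,\dots$ the players choose a row $i_t$ and a column $j_t$. Put $X_t=\sum_{s<t}e_{i_s}$ and $Y_t=\sum_{s<t}e_{j_s}$. Brown's *fictitious play* [5] is the rule
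$$i_t\in\arg\max_i(GY_t)_i,\qquad j_t\in\arg\min_j(G^\top X_t)_j .$$
The duality gap of the empirical strategies is
$$\operatorname{gap}_t=\frac{\max GY_t-\min G^\top X_t}{t}.$$
We ask how many rounds are needed, in the worst case, to make the gap at most $\varepsilon$.

### Previous results

Robinson [11] proved that the gap tends to zero. Shapiro [12] extracted from her proof the rate $O(t^{-1/(m+n-2)})$, which has remained the best general upper bound (see [2, 14]). It guarantees a fixed accuracy only after a number of rounds exponential in $m+n$.

Karlin [10] conjectured the rate $O(t^{-1/2})$. This holds for diagonal games with lexicographic tie-breaking [1], but it is false in general:

- Daskalakis and Pan [6] obtained the rate $\Theta(t^{-1/n})$ using adversarial tie-breaking.
- Wang [14] obtained $\Omega(t^{-1/3})$ without ties.
- Abernethy, Lazarsfeld and Wibisono [2] obtained $\Theta(t^{-1/k})$ without ties, using $(k+1)^2-5$ actions.

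These rates concern $t\to\infty$ in a fixed game, with constants that depend on the game. The exponential lower bound of [4] concerns the time until an equilibrium action is played, rather than the gap. To my knowledge, it was open whether polynomially many rounds suffice for a fixed small $\varepsilon$.

### New results

Say that a sequence of plays has *slack* $b$ if, for all $t$,
$$\big(\max GY_t-(GY_t)_{i_t}\big)+\big((G^\top X_t)_{j_t}-\min G^\top X_t\big)\le b .$$
Fictitious play has slack $0$. Its alternating version has slack $2$.

**Theorem 1.** There is an absolute constant $C$ such that, for every $0<\varepsilon\le2$, every sequence of plays with slack $b$ satisfies
$$\operatorname{gap}_t\le\varepsilon\qquad\text{for all }t\ge(1+b)(mn)^{C\varepsilon^{-2/3}}.$$
In particular, fictitious play satisfies $\operatorname{gap}_t=O\big((\log(mn)/\log t)^{3/2}\big)$ with an absolute constant.

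**Theorem 2.** There are absolute constants $c,\varepsilon_0>0$ with the following property. For all $0<\varepsilon\le\varepsilon_0$ and $n\ge\varepsilon^{-5}$, there are a skew-symmetric $G\in[-1,1]^{n\times n}$ and an opening move such that best responses are unique and $\operatorname{gap}_t>\varepsilon$ in every round
$$1\le t\le n^{c\,\varepsilon^{-2/3}/\log(1/\varepsilon)}.$$

Together, the theorems determine the degree of the polynomial up to a factor $O(\log(1/\varepsilon))$. I do not close this last factor. Some lower bound on $n$ is necessary in Theorem 2, because for fixed $n$ Shapiro's bound is polynomial in $1/\varepsilon$.

### Relation to earlier methods

A related construction is De Persis and Grammatico's integral dynamics for aggregative games [7]. Their agents interact only through two broadcast signals: a variable $\sigma$ that tracks the aggregate, and a multiplier $\lambda$ that integrates the violation of a coupling constraint. The multiplier enters through a skew-symmetric coupling, which cancels in the Lyapunov estimate.

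Our upper bound applies a similar skew cancellation over finite time windows, to the Lyapunov function of continuous-time fictitious play [9]. The lower bound builds similar broadcast signals inside a matrix game, with an integrating multiplier as in [7], so that all digits of a counter can communicate at once with bounded payoffs. This step produces the exponent $2/3$.

Other ingredients have precedents. The choice of a good time scale follows the pattern of quantitative differentiation [8] and entropy decrement [13]. Nested slow trajectories appear in [2, 6], and blocks that undo each other's progress appear in [14]. Ties are removed using Bennett's uncomputation trick [3].

Throughout, logarithms are natural and $C$ denotes an absolute constant that may change between occurrences.

## 2. Proof of Theorem 1

### 2.1. Reduction to a skew-symmetric integrator

Use von Neumann's symmetrization on $N=mn$ actions:
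$$A\big((i,j),(i',j')\big)=\tfrac12(G_{ij'}-G_{i'j}).$$
This matrix is skew-symmetric, with entries in $[-1,1]$. For real $t\ge0$, let $w(t)=(i_{\lfloor t\rfloor},j_{\lfloor t\rfloor})$ and define
$$Z(t)=\int_0^te_{w(s)}\,ds,\qquad V(t)=\max AZ(t),\qquad D(t)=V(t)\mathbf 1-AZ(t)\ge0 .$$
The function $V$ is $1$-Lipschitz, and $\operatorname{gap}_t=2V(t)/t$ at integer times. Since $A$ has zero diagonal, the slack condition gives
$$D_{w(t)}(t)\le\beta:=1+b\qquad(t\ge0).\tag{1}$$

For an interval $J$, let $\mu_J=|J|^{-1}\int_Je_{w(s)}\,ds$ be the distribution of play on $J$. Skew-symmetry gives $\mu_J^\top A\mu_J=0$, and hence
$$V(t')-V(t)=\langle\mu_{[t,t']},\,D(t')-D(t)\rangle.\tag{2}$$

The *dyadic subintervals* of $I$ are the closed intervals obtained from $I$ by repeated halving. With $H$ denoting entropy, define
$$
\begin{aligned}
P(I)&=\sum_{J\text{ dyadic in }I}\Big(\frac{|J|}{|I|}\Big)^{5/4}\mathrm{KL}(\mu_J\|\mu_I)\\
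&=\sum_{j\ge0}2^{-j/4}\Big(H(\mu_I)-2^{-j}\sum_{|J|=2^{-j}|I|}H(\mu_J)\Big).
\end{aligned}\tag{3}
$$
This nonnegative quantity measures how much the distribution of play varies within $I$.

### 2.2. Growth of $V$ costs entropy

**Lemma 3.** There is an absolute constant $K$ with the following property. Let $0<\omega\le1$ and $I=[t,t+h]$, where $h\ge K\beta/\omega$. If $V$ oscillates by at most $\omega h$ on $I$, then
$$\frac8h\int_{t+3h/8}^{t+h/2}|V(a+h/8)-V(a)|\,da\le h\Big(\frac\omega{64}+K\omega^{1/3}P(I)\Big).$$

*Proof.* Translate time, and divide time, $Z$, $V$ and $D$ by $h$. Now $I=[0,1]$, the oscillation of $V$ is at most $\omega$, and the bound in (1) is $\beta/h$. Write $\mu=\mu_I$ and $\kappa_J=\mathrm{KL}(\mu_J\|\mu)$. Put $p=\eta\omega^{2/3}$, where $\eta\le1$ is a small absolute constant to be chosen.

Call $a\in I$ *good* if every dyadic $J$ satisfies
$$\kappa_J\le p|J|^{-1/4}\Big(1+\frac{\operatorname{dist}(a,J)}{|J|}\Big).\tag{4}$$
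For a given $J$, the points violating (4) have measure at most $2|J|^{5/4}\kappa_J/p$. So the bad points have measure at most $2P(I)/p$. We prove three estimates at a good point $a$.

*(i) The path $Z$ is almost linear near $a$.* Let $s\in I$ and $\ell=|s-a|$. Up to a null set, the interval between $a$ and $s$ is the union of the maximal dyadic intervals it contains. There are at most two of each length.

Each such $J$ has $|J|+\operatorname{dist}(a,J)\le\ell$, so (4) gives $\kappa_J\le p\ell|J|^{-5/4}$. By Pinsker's inequality, $|J|\,\|\mu_J-\mu\|_1\le\sqrt{2p\ell}\,|J|^{3/8}$. Summing over $J$ gives
$$\|Z(s)-Z(a)-(s-a)\mu\|_1\le C\sqrt p\,|s-a|^{7/8}.\tag{5}$$

*(ii) Most actions are played near $a$.* For $i\in\operatorname{supp}\mu$, let $\ell_i$ be the distance from $a$ to the closure $S_i$ of $\{s\in I:w(s)=i\}$. Given $0<\ell\le1$, choose a dyadic $J\ni a$ with $\ell/2<|J|\le\ell$. The measure $\mu_J$ vanishes on $B=\{i:\ell_i>\ell\}$. Therefore
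$$\mu(B)\le-\log(1-\mu(B))\le\kappa_J\le Cp\,\ell^{-1/4}.$$
Integrating this tail bound gives
$$\sum_i\mu_i\ell_i^{2/3}\le Cp\int_0^1\ell^{-1/3-1/4}\,d\ell\le Cp.\tag{6}$$

*(iii) Actions played near $a$ have small deficit.* Suppose that $a\in[3/8,5/8]$ and $\ell_i\le1/8$. Choose $u\in S_i$ with $|u-a|=\ell_i$, and put $a'=2u-a\in I$. By (1) and continuity, $D_i(u)\le\beta/h$. Since $D_i(a')\ge0$,
$$D_i(a)\le\frac{2\beta}h+|V(a)+V(a')-2V(u)|+\|Z(a)+Z(a')-2Z(u)\|_1 .$$
The middle term is at most $2\min(\ell_i,\omega)\le2\omega^{1/3}\ell_i^{2/3}$. In the last term, apply (5) at $u$ and $a'$. The linear parts cancel, leaving at most $C\sqrt p\,\ell_i^{7/8}$. Hence
$$D_i(a)\le2\beta/h+C\omega^{1/3}\ell_i^{2/3}.\tag{7}$$

Now let $a\in[3/8,1/2]$, and suppose that both $a$ and $a+1/8$ are good. Put $\nu=\mu_{[a,a+1/8]}$, so that $\nu\le8\mu$. Estimate (7) applies at both endpoints to every action in $\operatorname{supp}\nu$. By (6), both $\langle\nu,D(a)\rangle$ and $\langle\nu,D(a+1/8)\rangle$ lie between $0$ and $2\beta/h+C\omega^{1/3}p$. Thus (2) gives
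$$|V(a+1/8)-V(a)|\le2\beta/h+C\eta\omega.$$
Choose $\eta$ so that $C\eta\le1/128$, and take $K\ge256$. The right side is then at most $\omega/64$.

The remaining points form a fraction at most $16P(I)/p$ of $[3/8,1/2]$, and at each of them the increment is at most $\omega$. They contribute at most $(16/\eta)\omega^{1/3}P(I)$ to the average. Taking also $K\ge16/\eta$ proves the lemma. ∎

### 2.3. Halving the slope

Let $\mathsf S(\omega,h)$ be the statement
$$|V(t_2)-V(t_1)|\le\omega\max(t_2-t_1,h)\qquad\text{for all }0\le t_1\le t_2 .$$

**Lemma 4.** Suppose that $\mathsf S(\omega,h)$ holds, where $0<\omega\le1$ and $h\ge K\beta/\omega$. Then $\mathsf S(\omega/2,2^{R+5}h)$ holds with $R=\lceil C\omega^{-2/3}\log N\rceil$.

*Proof.* Put $L=t_2-t_1$. If $L\le2^{R+4}h$, the required bound follows directly from $\mathsf S(\omega,h)$. Assume $L>2^{R+4}h$.

For the purpose of defining entropies, extend $w|_{[t_1,t_2)}$ periodically. Let $E_r$ and $P_r$ be the averages of $H(\mu_I)$ and $P(I)$ over all translates of an interval $I$ of length $2^{-r}L$. Then $0\le E_r\le\log N$, and (3) gives
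$$P_r=\sum_{j\ge0}2^{-j/4}(E_r-E_{r+j}).$$
Telescoping yields
$$\sum_{r=4}^{R+3}P_r\le\sum_{j\ge0}j2^{-j/4}\log N .$$
If the constant in $R$ is large enough, some $r\in\{4,\dots,R+3\}$ therefore has $P_r\le\omega^{2/3}/(64K)$. Put $\ell=2^{-r}L$, so that $h\le\ell\le L/16$.

Apply Lemma 3 to $[t,t+\ell]$ and integrate over $t\in[t_1,t_2-\ell]$. These windows do not wrap around, and the omitted windows have $P\ge0$. We obtain some $a\in[3\ell/8,\ell/2]$ with
$$\left|\int_{t_1}^{t_2-\ell}\big(V(t+a+\ell/8)-V(t+a)\big)\,dt\right|\le\frac{L\ell\omega}{32}.$$
The integral equals
$$\int_0^{\ell/8}\big(V(t_2-\ell+a+s)-V(t_1+a+s)\big)\,ds.$$
By $\mathsf S(\omega,h)$, this integrand differs from $V(t_2)-V(t_1)$ by at most $2\omega\ell$. Hence
$$|V(t_2)-V(t_1)|\le\omega L/4+2\omega\ell\le\omega L/2.\qquad∎$$

Since $V$ is $1$-Lipschitz, $\mathsf S(1,K\beta)$ holds. Iterating Lemma 4 gives $\mathsf S(2^{-q},h_q)$ for every $q\ge0$, where
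$$h_q\ge2^qK\beta,\qquad \log(h_q/\beta)\le C\,2^{2q/3}\log N.$$
For $t\ge h_q$ we have $\operatorname{gap}_t=2V(t)/t\le2^{1-q}$. Taking the least $q$ with $2^{1-q}\le\varepsilon$ proves Theorem 1. ∎

## 3. A counter driven by broadcast signals

For the lower bound, we first allow arbitrary initial scores. Section 5 removes them.

A *run* of length $T$ consists of a skew-symmetric matrix $A$ indexed by a finite set of letters, an initial score vector $u$, and a word $w_0,\dots,w_{T-1}$. Put
$$U_t=u+\sum_{s<t}Ae_{w_s},\qquad V_t=\max U_t,\qquad \rho=(U_T-u)/T.$$
We call $\rho$ the *drift*. The run is a *$\delta$-run of slope $v$* if:

- $w_t$ is the unique maximizer of $U_t$ for $0\le t<T$;
- $V_0=0$, and $|V_t-vt|\le\delta$ for $0\le t\le T$.

**Proposition 5.** Let $d\ge16$ be a power of $4$, and put $k=d/4$. There exist an integer $Q\ge3$, a slope $v\in[d^{-3/2}/221,1]$, a multiple $\hat T\ge2^k$ of $Q$, and a set of $\hat N\le63d^{5/2}$ letters, partitioned into *slots* indexed by $\mathbb Z_Q$, with the following property. For every $\delta>0$ there is a $\delta$-run of slope $v$ and length $\hat T$ such that:

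**(a)** The entries of $A$ have absolute value at most $56$ and vanish between letters of the same slot. Also $\|\rho\|_\infty\le16$.

**(b)** At each time $0\le t\le\hat T$, the maximum score is attained in slot $t$. Scores in slot $t-1$ are at most $v(t-1)+\delta$. Scores in all other slots are at most $vt-23$.

The proof occupies the rest of this section. We prescribe a word, and then choose payoffs that force it.

### 3.1. The counter

For $a\in\mathbb Z_4=\{0,1,2,3\}$, put $\mathrm{lo}(a)=(-1)^a$ and $\mathrm{hi}(a)=(-1)^{\lfloor a/2\rfloor}$. Let $\Gamma(a,b)$ be $1$ if $a=b+1$, be $-1$ if $a=b-1$, and be $0$ otherwise.

For levels $l=0,\dots,k-1$ and real $y$, define
$$\theta_l(y)=\lfloor y/2^l\rfloor\bmod4.$$
Adjacent levels share a bit: $\mathrm{hi}(\theta_l)=\mathrm{lo}(\theta_{l+1})$. Index the coordinates of $\mathbb R^d$ by pairs $(l,a)$. For an integer $\tau$, let $x(\tau)\in\{0,1\}^d$ be the indicator of the $k$ pairs $(l,\theta_l(\tau))$.

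Define a skew-symmetric $d\times d$ matrix $B$ by
$$B_{(l,a),(l,b)}=3\Gamma(a,b),\qquad B_{(l+1,b),(l,a)}=-B_{(l,a),(l+1,b)}=\mathrm{lo}(b)\,\mathrm{hi}(a),$$
with all other entries zero. Its rows have $\ell_1$-norm at most $14$, and $\|Bx(\tau)\|_\infty\le5$.

**Lemma 6.** There is $z\in\mathbb R^d$ such that, for each $0\le\tau<2^k$ and each level $l$, the function
$$a\mapsto\Big(z+\sum_{s<\tau}Bx(s)+\tfrac12Bx(\tau)\Big)_{(l,a)}\tag{8}$$
has its unique maximum at $a=\theta_l(\tau)$. The maximum is $\tau$ if $l=k-1$, and $0$ otherwise.

*Proof.* Put
$$E(a,b)=3\Gamma(a,b)+\mathrm{lo}(a)\mathrm{lo}(b)-\mathrm{hi}(a)\mathrm{hi}(b).$$
Then $E(a,a)=0$, $\sum_bE(a,b)=0$, and $E(a,a+1)<0<E(a,a-1)$.

There is therefore a continuous periodic function $F_{l,a}$ with slope $E(a,\theta_l(y))$ that vanishes on the cells where $\theta_l=a$. It decreases on the next cell, is affine on the following cell, and increases to zero on the third. Half-integers are not cell endpoints. Thus $F_{l,a}(\tau+\frac12)$ is zero if $a=\theta_l(\tau)$, and negative otherwise.

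The shared-bit identity gives
$$(Bx)_{(l,a)}=E(a,\theta_l)-\mathbf 1_{l=0}\,\mathrm{lo}(a)\mathrm{lo}(\theta_0)+\mathbf 1_{l=k-1}\,\mathrm{hi}(a)\mathrm{hi}(\theta_{k-1}).$$
Integrate this from $0$ to $\tau+\frac12$. The integral of $\mathrm{lo}(\theta_0)$ is always $\frac12$. The integral of $\mathrm{hi}(\theta_{k-1})$ is $\tau+\frac12$, because $\tau<2^k$. Choose $z$ to cancel the constant terms. Then (8) equals
$$F_{l,a}(\tau+\tfrac12)+\mathbf 1_{l=k-1}\,\mathrm{hi}(a)\,\tau.$$
Since $\mathrm{hi}(\theta_{k-1}(\tau))=1$, the claim follows. ∎

### 3.2. Two codes

There are orthogonal bases $\mathcal H,\mathcal H'\subset\{\pm1\}^d$ of $\mathbb R^d$ such that
$$|\langle h,h'\rangle|=\sqrt d\qquad(h\in\mathcal H,\ h'\in\mathcal H').\tag{9}$$
In dimension $4$, take the rows of the Sylvester–Hadamard matrix and the four sign vectors with exactly one minus sign. In dimension $d$, take tensor powers.

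Put $\mathcal D=\{0\}\cup\pm\mathcal H$, $\mathcal D'=\{0\}\cup\pm\mathcal H'$ and $M=5d^{3/2}$. For $y\in\mathbb Z^d$ with $\|y\|_\infty\le5$, define its *$\mathcal D$-code* $g_1,\dots,g_M$ greedily. The vector $g_q$ is the element of $\mathcal D$ nearest to the residual $dy-\sum_{q'<q}g_{q'}$, with ties resolved by a fixed order. Then
$$g_1+\dots+g_M=dy.\tag{10}$$

Indeed, $dy=\sum_{h\in\mathcal H}\langle y,h\rangle h$ has integer coefficients whose absolute values sum to at most $d\|y\|_2\le M$. Each greedy step lowers this sum by one until the residual is zero. After that, every step chooses $0$. Define $\mathcal D'$-codes in the same way.

### 3.3. The word and the broadcast payoffs

The word consists of *ticks* $\tau=0,\dots,2^k-1$. In each tick, every slot has one turn, in the order below. Each slot has its own copy of the letters it uses.

1. There are $k$ *reader* slots with letters $\mathbb Z_4$. Reader $l$ plays $\theta_l(\tau)$.
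2. There are $M$ *$\sigma$-slots* with letters $\mathcal D$. They play the $\mathcal D$-code of $x(\tau)$.
3. For each level $l$, there are $\sqrt d$ *$x$-slots* with letters $(l,a)$, $a\in\mathbb Z_4$. Each plays $(l,\theta_l(\tau))$.
4. There are $M$ *$\lambda$-slots* with letters $\mathcal D'$. They play the $\mathcal D'$-code of $Bx(\tau)$.
5. Every reader, $\sigma$-slot and $\lambda$-slot has a *twin*, which repeats its letter. The twins play in the reverse order of their originals.
6. There is one idle slot with a single letter.

The number of slots is
$$Q=2k+4M+k\sqrt d+1.$$
It is odd and lies between $20d^{3/2}$ and $21d^{3/2}$. There are at most $(2d+1)Q\le63d^{5/2}$ letters. The readers and twins serve only to remove ties.

For an $x$-letter $i=(l,a)$, a $\sigma$-letter $g$ and a $\lambda$-letter $g'$, set
$$A^0(i,g)=(Bg)_i,\qquad A^0(i,g')=g'_i,\qquad A^0(g',g)=\frac{\langle g',g\rangle}{\sqrt d}.$$
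Extend $A^0$ skew-symmetrically, with all other entries zero. By (9), its entries have absolute value at most $14$. Give each $x$-letter $i$ the initial score $2dz_i$, and all other letters the initial score $0$.

Consider one tick, and write $x=x(\tau)$. By (10), the score increments during its three main phases are:

| Letter | $\sigma$-phase | $x$-phase | $\lambda$-phase |
|---|---|---|---|
| $\sigma$-letter $g$ | $0$ | $\sqrt d\,\langle g,Bx\rangle$ | $-\sqrt d\,\langle g,Bx\rangle$ |
| $x$-letter $i$ | $d(Bx)_i$ | $0$ | $d(Bx)_i$ |
| $\lambda$-letter $g'$ | $\sqrt d\,\langle g',x\rangle$ | $-\sqrt d\,\langle g',x\rangle$ | $0$ |

The last row is the integral action of [7]: the $\lambda$-scores accumulate the discrepancy between the broadcast copy and the true state.

At the turn of any slot other than an $x$-slot, all its letters have score $0$. At the turn of an $x$-slot, its scores are $2d$ times (8).

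Consequently, in tick $\tau$ the prescribed letter is best within its slot $s$, and has score $\alpha_s\tau$. Here $\alpha_s=2d$ for the $\sqrt d$ $x$-slots of level $k-1$, and $\alpha_s=0$ for all other slots. In each $x$-slot, the best letter is unique.

### 3.4. Forcing the order of the slots

Number the slots $0,\dots,Q-1$ in order of play, and put
$$v=\frac{\sum_s\alpha_s}{Q^2}=\frac{2d^{3/2}}{Q^2},\qquad \gamma_s=v-\frac{\alpha_s}Q.$$
Then $d^{-3/2}/221\le v\le1$, $\sum_s\gamma_s=0$, and $|\gamma_s-\gamma_{s'}|\le1$.

Let $\Lambda(s,s')$ be $1$ if $(s-s')\bmod Q$ lies in $(0,Q/2)$, be $-1$ if it lies in $(Q/2,Q)$, and be $0$ if $s=s'$. This matrix is skew-symmetric and has zero row sums. For letters $i,i'$ in slots $s,s'$, define
$$A^1(i,i')=A^0(i,i')+\gamma_s-\gamma_{s'}+40\Lambda(s,s').$$
The entries have absolute value at most $55$ and vanish within slots. Over any whole number of ticks the $\Lambda$-term cancels, so the drift is at most $15$.

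The new terms do not affect comparisons within a slot. They add $Q\gamma_s$ per tick to all scores in slot $s$, and $\alpha_s+Q\gamma_s=vQ$. We may therefore add a constant to the initial scores of each slot so that the prescribed letter at time $t$ has score exactly $vt$.

Now follow any letter between consecutive turns $t_0$ and $t_0+Q$ of its slot. Its scores at those times are at most $vt_0$ and $v(t_0+Q)$. In between, its score:

- is unchanged in the first step;
- falls by at least $25$ in each of the next $(Q-1)/2$ steps;
- rises by at least $25$ in each of the last $(Q-1)/2$ steps.

Thus, for $Q\le t\le(2^k-1)Q$,
$$
\begin{aligned}
U_t(i)&\le v(t-1)&&\text{for }i\text{ in slot }t-1,\\
U_t(i)&\le vt-24&&\text{for }i\text{ outside slots }t-1\text{ and }t.
\end{aligned}\tag{11}
$$

### 3.5. Removing ties within slots

Give the $x$-slots and the idle slot rank $0$. Give the readers, $\sigma$-slots and $\lambda$-slots ranks $1,2,\dots$ in order of play. Give each twin the rank of its original. The *count* of a letter is the number of times it has been played so far.

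**Claim.** For each letter $i$ of positive rank, there is an affine function $f_i$ of the counts of letters of strictly lower rank, with the following property. At every turn of a slot of positive rank, the prescribed letter uniquely maximizes $f_i$ within that slot.

*Readers and their twins.* Fix a level $l$. Let $\phi_a$ be the continuous periodic function with slope $\Gamma(a,\theta_l(y))$ that vanishes on the cells where $\theta_l=a$. At an integer $\tau$, the value $\phi_a(\tau)$ is an integer in $[-2^l,0]$. It is an affine function of the counts in one $x$-slot of level $l$ after $\tau$ ticks. It vanishes exactly when $a\in\{\theta_l(\tau-1),\theta_l(\tau)\}$.

It follows that
$$\phi_a(\tau)+2^{-l-1}\phi_{a-1}(\tau)$$
is uniquely maximized at $a=\theta_l(\tau)$. Similarly,
$$\phi_a(\tau)+2^{-l-1}\phi_{a+1}(\tau)$$
is uniquely maximized at $a=\theta_l(\tau-1)$. Use the first function for the reader, which plays before the $x$-phase. Use the second for its twin, which plays after that phase and sees the counts of one more tick.

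*Code slots and their twins.* Consider the turn of a $\sigma$-slot or $\lambda$-slot, or of its twin. Every original slot of smaller positive rank has played in the current tick, and its twin has not. The difference between their count vectors is therefore the indicator of the letter played in this tick.

Hence the residual $y$ in the relevant greedy step is a linear function of lower-rank counts. Take $f_g=2\langle g,y\rangle-\|g\|^2+c_g$, where the constants $c_g\in[0,1)$ encode the fixed tie-breaking order. The other terms are integers, so $f_g$ selects the greedy letter uniquely. This proves the claim.

Now let $\eta>0$. For each letter $i$ of rank $j\ge1$, write $f_i=f_{i0}+\sum_{i'}f_{ii'}\operatorname{count}(i')$. Add $\eta^jf_{i0}$ to its initial score. Add $\eta^jf_{ii'}$ to $A^1(i,i')$, and subtract the same amount from $A^1(i',i)$. The matrix remains skew-symmetric and zero within slots.

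Along the fixed finite word, the score of a letter of rank $j\ge1$ changes by $\eta^jf_i+O(\eta^{j+1})$. Scores of rank $0$ change by $O(\eta)$. For sufficiently small $\eta$, every prescribed letter is therefore uniquely best within its slot. By (11), it is also uniquely best overall for $Q\le t\le(2^k-1)Q$.

Discard the first and last ticks, and subtract a constant from all scores to make the new $V_0$ zero. The remaining length is $\hat T=(2^k-2)Q\ge2^k$. For any given $\delta$, a sufficiently small $\eta$ gives a $\delta$-run satisfying (a) and (b). This proves Proposition 5. ∎

## 4. Nesting runs

Fix $d$ and the slope $v$ from Proposition 5. Call $(N,T)$ *feasible* if, for every $\delta>0$, there is a $\delta$-run of slope $v$ and length $T$ with at most $N$ letters, entries bounded in absolute value by $72$, and $\|\rho\|_\infty\le16$. In particular, $(\hat N,\hat T)$ is feasible.

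For a feasible pair, we may also require
$$V_t<vt\qquad(1\le t\le T).\tag{12}$$
To see this, take a $\delta'$-run with $\delta'<v/2$, and multiply $A$ and $u$ by $1-2\delta'/v$. The result is a $(2T+1)\delta'$-run satisfying (12).

**Lemma 7.** If $(N,T)$ is feasible, then so is $(\hat NN,\hat TT)$.

*Proof.* Let $0<\delta\le1$. Take an inner $\delta$-run $(A,u,w)$ of length $T$ satisfying (12), with drift $\rho$. Put $\zeta=vT-V_T\in(0,\delta]$. Take an outer run $(\hat A,\hat u,\hat w)$ from Proposition 5 with accuracy $\zeta/(3T)$. Hats will denote its scores and their maxima.

The new letters are pairs $(i,j)$ of an outer and an inner letter. If $i,i'$ lie in slots $s,s'$, set
$$\tilde A\big((i,j),(i',j')\big)=\hat A(i,i')+\mathbf 1_{s=s'}A(j,j')-\mathbf 1_{s'=s+1}\,\rho(j)+\mathbf 1_{s=s'+1}\,\rho(j').$$
The last two terms make each slot reset the inner scores of its predecessor. The matrix is skew-symmetric. Its entries are bounded by $72$ within a slot, and by $56+16=72$ between slots.

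At time $t=\tau T+r$, where $0\le r<T$, play $(\hat w_\tau,w_r)$. Skew-symmetry of $A$ gives
$$\sum_{q<T}\rho(w_q)=0.\tag{13}$$
We claim that, with suitable initial scores, a letter $(i,j)$ with $i$ in slot $s$ has score
$$
(T-r)\hat U_\tau(i)+r\hat U_{\tau+1}(i)+
\begin{cases}
U_r(j),&s\equiv\tau,\\
u(j)+(T-r)\rho(j),&s\equiv\tau-1,\\
u(j)+\sum_{q<r}\rho(w_q),&s\equiv\tau+1,\\
u(j),&\text{otherwise}.
\end{cases}\tag{14}
$$
Define the initial scores by (14) at $\tau=r=0$. The increments in $r$ agree with $\tilde A$. The values at $(\tau,T)$ and $(\tau+1,0)$ agree by (13) and $U_T=u+T\rho$. This proves (14).

We now compare the slots, using $u\le0$.

*The current slot.* Here $\hat U_{\tau+1}(i)=\hat U_\tau(i)$, so the score is $T\hat U_\tau(i)+U_r(j)$. Its unique maximizer is the prescribed pair. The maximum $T\hat V_\tau+V_r$ is within $2\delta$ of $vt$. When $r=0$, it is at least $vt-\zeta/3$.

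*The previous slot.* At $r=0$, property (b) bounds its scores by
$$v(\tau-1)T+\zeta/3+V_T=v\tau T-2\zeta/3.$$
At $r=T$, they are at most $v(\tau+1)T-23T$. They are affine in $r$, so for $r\ge1$ they are at most $vt-23$.

*All other slots.* By (13), $\sum_{q<r}\rho(w_q)\le16(T-r)$. Property (b) therefore bounds their scores by
$$vt-23(T-r)+\zeta/3+16(T-r)\le vt-6.$$

Thus the prescribed pair is always the unique maximizer. The same estimates at $\tau=\hat T$, $r=0$ control the final maximum, and the initial maximum is $0$. We have constructed a $2\delta$-run.

Finally, $Q$ divides $\hat T$, so (14) shows that the drift of $(i,j)$ equals the outer drift of $i$. Its absolute value is at most $16$. ∎

## 5. Proof of Theorem 2

It remains to generate the initial scores within the game, while keeping the gap large from the first round.

**Lemma 8.** Let $(N,T')$ be feasible, and let $2\le T\le T'$. There is a skew-symmetric game with payoffs in $[-1,1]$ and at most
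$$N\big(2+144v^{-1}\log T\big)$$
actions in which, after a suitable opening move, best responses are unique and $\operatorname{gap}_t\ge v/36$ for all $1\le t\le T$.

*Proof.* Take a $\delta$-run $(A,u,w)$ satisfying (12), with $\delta<v/T$. In particular, $V_r\ge0$ for every $r$.

We divide play into phases. Phase $0$ consists of a single new action, played by both players in round $0$. Define
$$t_1=1,\qquad \ell_q=\lceil vt_q/72\rceil,\qquad t_{q+1}=t_q+\ell_q.$$
For each $q\ge1$ with $t_q\le T$, phase $q$ starts at time $t_q$ and plays $w_0,\dots,w_{\ell_q-1}$. It uses fresh copies of the letters occurring in this prefix. The prefix exists because $\ell_q\le T$. Since $t_{q+1}\ge(1+v/72)t_q$, there are at most $2+144v^{-1}\log T$ phases.

Within a phase, use the payoffs $A$. If $j$ belongs to phase $q\ge1$ and $j'$ to an earlier phase, set
$$G(j,j')=-G(j',j)=v+\frac{v+u(j)}{t_q}.\tag{15}$$
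The letter $j$ equals $w_r$ for some $r<vt_q/72$. Hence $0\ge u(j)\ge V_r-72r\ge-vt_q$, and (15) lies in $(0,2v]$.

Start all scores at zero, and consider a time $t=t_q+r$ with $q\ge1$ and $0\le r<\ell_q$.

*Letters of phase $q$* have scores $vt_q+v+U_r(j)$. The prescribed letter uniquely maximizes them. Its score is at least $vt_q+v$, and also at least $vt+v-\delta$.

*Letters of a later phase $q'$* have scores at most
$$t(v+v/t_{q'})\le vt+v-v/T<vt+v-\delta.$$

*Letters of an earlier phase $q'$* had scores strictly below $vt_{q'+1}+v$ when that phase ended. This follows from (12) for $q'\ge1$, and is immediate for phase $0$. By (15), their scores have not increased since. They are therefore strictly below $vt_q+v$.

Because $G$ is skew-symmetric, both players have the same best responses when their histories agree. By induction, fictitious play follows the prescribed word uniquely. The maximum score is at least $vt$, so the gap is at least $2v$. Dividing $G$ by $72$ proves the lemma. ∎

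We now choose the parameters. For sufficiently small $\varepsilon$, let $d\ge16$ be the largest power of $4$ with $d^{3/2}\le1/(8000\varepsilon)$. Then
$$k=d/4=\Theta(\varepsilon^{-2/3}),\qquad v/36>\varepsilon,\qquad \hat N\le\varepsilon^{-2}.$$
Given $n\ge\varepsilon^{-5}$, put
$$r=\left\lfloor\frac{\log n}{5\log(1/\varepsilon)}\right\rfloor\ge1,\qquad T=2^{kr}.$$
By Lemma 7, the pair $(\hat N^r,\hat T^r)$ is feasible, and $T\le\hat T^r$. Lemma 8 gives a game with at most
$$\varepsilon^{-2r}(2+4kr/\varepsilon)\le r\varepsilon^{-2r-2}\le\varepsilon^{-5r}\le n$$
actions. Pad it to exactly $n$ actions by adding actions that receive $-1$ against every original action and $0$ against each other, keeping the matrix skew-symmetric. These actions have negative scores in rounds $1,\dots,T$, so they are not chosen.

In all these rounds, best responses are unique and the gap exceeds $\varepsilon$. Finally,
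$$\log T=kr\log2\ge c\,\frac{\varepsilon^{-2/3}}{\log(1/\varepsilon)}\log n.$$
This proves Theorem 2. ∎

## References

1. J. Abernethy, K. A. Lai, A. Wibisono. Fast convergence of fictitious play for diagonal payoff matrices. *SODA*, 2021. arXiv:1911.08418.
2. J. Abernethy, J. Lazarsfeld, A. Wibisono. Arbitrarily slow polynomial convergence of fictitious play. arXiv:2610.08768, 2026.
3. C. H. Bennett. Logical reversibility of computation. *IBM J. Res. Develop.* 17, 1973.
4. F. Brandt, F. Fischer, P. Harrenstein. On the rate of convergence of fictitious play. *Theory Comput. Syst.*, 2013.
5. G. W. Brown. Iterative solution of games by fictitious play. In *Activity Analysis of Production and Allocation*, Wiley, 1951.
6. C. Daskalakis, Q. Pan. A counter-example to Karlin's strong conjecture for fictitious play. *FOCS*, 2014. arXiv:1412.4840.
7. C. De Persis, S. Grammatico. Continuous-time integral dynamics for monotone aggregative games with coupling constraints. arXiv preprint, May 2018.
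8. J. R. Dorronsoro. A characterization of potential spaces. *Proc. Amer. Math. Soc.* 95, 1985.
9. C. Harris. On the rate of convergence of continuous-time fictitious play. *Games Econom. Behav.* 22, 1998.
10. S. Karlin. *Mathematical Methods and Theory in Games, Programming, and Economics*. Addison-Wesley, 1959.
11. J. Robinson. An iterative method of solving a game. *Ann. of Math.* 54, 1951.
12. H. N. Shapiro. Note on a computation method in the theory of games. *Comm. Pure Appl. Math.* 11, 1958.
13. T. Tao. The logarithmically averaged Chowla and Elliott conjectures for two-point correlations. *Forum Math. Pi* 4, 2016.
14. Y. Wang. Tie-breaking agnostic lower bound for fictitious play. arXiv:2507.09902, 2025.
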